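\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Leb}{\mathrm{Leb}}

\title{\textbf{Optimal regularity for purely absolutely continuous spectrum of quasi-periodic Schr\"odinger operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Schr\"odinger operator on $\Z$ with a small analytic quasi-periodic potential and Diophantine frequency has purely absolutely continuous spectrum. Avila and Damanik asked for the weakest regularity under which this remains true. We prove that it holds, for every phase, for potentials of class $C^l$ with $l>2\tau$, where $\tau$ is the Diophantine exponent of the frequency, and that it fails for $l<2\tau$. For almost every frequency in $\R^d$, it holds if and only if $l>2d$.
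\end{abstract}

\section{Introduction and main results}\label{s1}

We study the operators on $\ell^2(\Z)$ given by
\[ (H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n, \quad x\in\T^d=\R^d/\Z^d, \]
where $d\geq1$, the potential $V:\T^d\to\R$ is continuous, and the frequency $\alpha\in\R^d$ satisfies $k\cdot\alpha\notin\Z$ for all $k\in\Z^d\setminus\{0\}$. The spectrum $\Sigma$ of $H_x$ does not depend on the phase $x$. For a solution of $H_xu=Eu$, the vector $(u_n,u_{n-1})$ is the image of $(u_0,u_{-1})$ under the transfer matrix
\[ S_n(x)=S(x+(n-1)\alpha)\cdots S(x), \quad S(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}, \]
and the Lyapunov exponent is $L(E)=\lim n^{-1}\int\log|S_n(x)|\,dx$. The integrable case is $V=0$: then $S$ is conjugate to a rotation for $|E|<2$, and the spectrum $[-2,2]$ is purely absolutely continuous.

\medskip

This picture survives a small analytic perturbation under the Diophantine condition
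\begin{equation}\label{dioph}
\|k\cdot\alpha\|\geq\gamma|k|^{-\tau}, \quad k\in\Z^d\setminus\{0\}, \tag{$D_{\gamma,\tau}$}
\end{equation}
where $\gamma>0$, $\tau\geq d$, $\|\cdot\|$ is the distance to $\Z$ and $|k|=|k_1|+\cdots+|k_d|$. Working with operators on the real line, Dinaburg and Sinai (\cite{DS75}) showed by KAM theory that some absolutely continuous spectrum persists. Eliasson (\cite{Eli92}), using the treatment of resonances of Moser and P\"oschel (\cite{MP84}), showed that no singular spectrum appears. For $d=1$, Bourgain and Jitomirskaya (\cite{BJ02}) obtained purely absolutely continuous spectrum for almost every phase under a smallness condition independent of $\alpha$, and this was extended to every phase in~\cite{AJ10}.

On the other hand, Avila and Damanik (\cite{AD05}) proved that for a generic continuous $V$ and almost every $\lambda>0$, the potential $\lambda V$ gives no absolutely continuous spectrum. In the introduction of that paper they posed the problem of finding the weakest regularity under which a result of the type of~\cite{BJ02} holds. Following work on almost reducibility in finite differentiability (\cite{Cha12},~\cite{CCYZ19}), Cai (\cite{Cai22}) proved that the spectrum is purely absolutely continuous for small potentials of class $C^l$ when $l$ is a large multiple of $\tau$. The weakest requirement we know of is $l>14\tau+2$ (\cite{CLW25}). Recently Wang and You (\cite{WY26}) obtained the same conclusion for certain nowhere differentiable potentials, such as Weierstrass functions, whose Fourier series have a special structure.

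\medskip

We solve the problem of Avila and Damanik in the scale of H\"older spaces: the threshold is $l=2\tau$. It can be guessed as follows. Along an orbit, the mode $|k|^{-l}\cos(2\pi k\cdot x)$ varies slowly and forms wells of width $\|k\cdot\alpha\|^{-1}$. At an edge of the spectrum, these wells trap a particle when their depth $|k|^{-l}$ exceeds the kinetic energy $\|k\cdot\alpha\|^2$. The main task is to show that nothing worse happens anywhere in the spectrum.

For this we use a linearly convergent scheme applied to analytic approximations, following Bounemoura (\cite{Bou20}). A KAM torus is both the image of a conjugacy and a graph. He observed that the graph ignores reparametrizations, so that it obeys better estimates than the conjugacy, and that the graph alone suffices to carry a measure estimate from frequency space to phase space. There is a similar picture in our problem: the scheme produces conjugacies $B_j(x)\in\mathrm{SL}(2,\R)$ which bring $S$ close to a rotation, and the almost invariant graph is $\Gamma_j(x)=B_j(x)\cdot i$ in the hyperbolic plane. Each resonance inserts a rapidly oscillating rotation into $B_j$, but this rotation does not move $\Gamma_j$. We therefore estimate neither the derivatives of $B_j$ nor its dependence on $E$. We move the graph as little as possible at each step and record how far it goes. This gives a nearly optimal lower bound on all solutions, and that bound turns a count of resonant frequencies into an estimate on the spectral measure.

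\medskip

Here are the precise statements. For $l>0$, $C^l$ is the usual H\"older space on $\T^d$ (the space of $l$ times continuously differentiable functions if $l$ is an integer).

\begin{Main}\label{thmA}
Let $\alpha$ satisfy~\eqref{dioph} and let $l>2\tau$. There is a constant $c>0$, depending only on $d$, $\tau$ and $l$, such that if
\[ |V|_{C^l}\leq c\gamma^2, \]
then $H_x$ has purely absolutely continuous spectrum for every $x\in\T^d$.
\end{Main}

\begin{Main}\label{thmB}
Let $l>0$ and assume that
\begin{equation}\label{approx}
\liminf_{|k|\to\infty}\;|k|^{l/2}\,\|k\cdot\alpha\|\,\log|k|=0.
\end{equation}
Then there is a dense set of $V\in C^l$ such that, for almost every $\lambda\in\R$, the Lyapunov exponent of the potential $\lambda V$ is positive in a neighborhood of the top of the spectrum. For these potentials $\lambda V$, the operator $H_x$ has non-empty singular spectrum for every $x\in\T^d$.
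\end{Main}

Let $\tau(\alpha)\in[d,+\infty]$ be the infimum of the exponents $\tau$ for which~\eqref{dioph} holds with some $\gamma>0$.

\begin{corollary}\label{cor}
Consider the following assertion: for every $V\in C^l$ and every sufficiently small $\lambda$, the operators with potential $\lambda V$ have purely absolutely continuous spectrum. It is true if $l>2\tau(\alpha)$ and false if $l<2\tau(\alpha)$. For almost every $\alpha\in\R^d$, it is true if and only if $l>2d$.
\end{corollary}

Indeed, \eqref{approx} holds whenever $l<2\tau(\alpha)$. For almost every $\alpha$ we have $\tau(\alpha)=d$, and by the Khintchine--Groshev theorem (\cite{Spr79}) the inequality $\|k\cdot\alpha\|<(|k|^d\log|k|\log\log|k|)^{-1}$ has infinitely many solutions, so that~\eqref{approx} also holds for $l=2d$.

The only case we leave open is the endpoint $l=2\tau(\alpha)$ for the null set of frequencies at which~\eqref{approx} then fails, such as the badly approximable ones. We will also see in Remark~\ref{uniform} that, unlike in the analytic case with $d=1$, the smallness condition of Theorem~\ref{thmA} cannot be made independent of $\gamma$ for any finite $l$.

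\section{KAM theorem with resonances}\label{s2}

We deduce Theorem~\ref{thmA} from a statement on transfer matrices which covers all energies in the spectrum, resonant or not. Vectors in $\R^2$ carry the Euclidean norm, and matrices and operators carry the operator norm; all are written $|\cdot|$. In Sections~\ref{s2} and~\ref{s3}, the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $d$, $\tau$ and $l$.

Let $D_N(x)$ be the restriction of $H_x$ to $\{0,\dots,N-1\}$, and let $\zeta_N(x,E)$ be the number of its eigenvalues greater than $E$.

\begin{Main}\label{thmC}
Let $\tau>d$ and $l>2\tau$. There are constants $C$ and $\Lambda_0$, and for each $\Lambda\geq\Lambda_0$ a constant $0<c\leq1$, depending otherwise only on $d,\tau,l$, with the following property. If $\alpha$ satisfies~\eqref{dioph} and $|V|_{C^l}\leq c\gamma^2$, there are integers $N_j\geq\Lambda^{j\tau}$ and sets $\mathcal{R}_j\subseteq\Sigma$, $j\geq1$, such that:

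\noindent
$(1)$ For all $E\in\Sigma$, $x\in\T^d$ and $v\in\R^2$,
\[ \max_{0\leq n\leq N_j}|S_n(x)|\leq N_j^2, \qquad \sum_{n=1}^{N_j-1}|S_n(x)v|^2\geq C^{-j}N_j|v|^2. \]

\noindent
$(2)$ For each $x$, the function $E\mapsto\zeta_{N_j}(x,E)$ takes at most $c^{-1}j\Lambda^{jd}$ values on $\mathcal{R}_j$.

\noindent
$(3)$ If $E\in\Sigma$ lies in only finitely many $\mathcal{R}_j$, then $\sup_{n\geq0}\sup_x|S_n(x)|<\infty$.
\end{Main}

It matters that $C$ does not depend on $\Lambda$, since this makes the loss $C^j$ an arbitrarily small power of $N_j$. The proof is given in Section~\ref{s3}. To apply the theorem we need two lemmas, valid for any potential.

Fix $x$ and write $H=H_x$, $D_N=D_N(x)$. Let $\mu_n$ be the spectral measure of the basis vector $e_n\in\ell^2(\Z)$, and set
\[ \mu=\mu_0+\mu_{-1}, \qquad \nu_N=\mu_0+\cdots+\mu_{N-1}. \]

\begin{lemma}\label{compare}
Each $\mu_n$ is absolutely continuous with respect to $\mu$. If $\sum_{n=1}^{N-1}|S_n(x)v|^2\geq b|v|^2$ for all $v\in\R^2$ and all $E$ in a Borel set $X$, then $b\mu(X)\leq2\nu_N(X)$.
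\end{lemma}

\begin{proof}
We have $e_{n+1}+e_{n-1}=(H-V(x+n\alpha))e_n$. So the pair $(e_0,e_{-1})$ is cyclic, which gives the first claim. Moreover $(e_n,e_{n-1})$ is obtained from $(e_0,e_{-1})$ by applying the polynomial matrix $S_n(x)$ with $E$ replaced by $H$. The matrix spectral measure of $(e_0,e_{-1})$ has the form $\mathcal{W}\mu$, where $\mathcal{W}(E)$ is real, symmetric, non-negative and of trace one. Hence $\mu_n+\mu_{n-1}=\mathrm{tr}(\mathcal{W}S_n^TS_n)\mu$, and it remains to sum over $1\leq n\leq N-1$.
\end{proof}

The next lemma rests on the fact, familiar in numerical linear algebra (\cite{BT17}), that the solution of a Sylvester equation with a low rank right-hand side has rapidly decaying singular values.

\begin{lemma}\label{trace}
Let $I$ be an interval of length $|I|>0$. Then $\nu_N(I)\leq3$ in each of the following cases:

\noindent
$(a)$ the midpoint $E$ of $I$ is at distance at least $|I|$ from the eigenvalues of $D_N$;

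\noindent
$(b)$ $I$ contains an energy $E$ at which $2N|I|\,|S_n(y)|\leq1$ for all $0\leq n\leq N$ and $y\in\T^d$.
\end{lemma}

\begin{proof}
Let $\chi:\ell^2(\Z)\to\C^N$ be the restriction map. In both cases there is an operator $G$ on $\C^N$ such that
\[ \mathrm{rank}\,(\chi-G\chi(H-E))\leq2, \qquad |G|\,\sup_{E'\in I}|E'-E|\leq1/2. \]
In case $(a)$ take $G=(D_N-E)^{-1}$, and note that $\chi H-D_N\chi$ has rank at most two. In case $(b)$ let $Gf$ be the solution of $(H-E)u=f$ with $u_{-1}=u_0=0$. The entries of $G$ are zero or entries of transfer matrices of length less than $N$, so $|G|\leq(2|I|)^{-1}$. Also $\chi\psi-G\chi(H-E)\psi$ is the restriction of a solution of the homogeneous equation, and these solutions form a plane.

Put $X=\chi\mathbf{1}_I(H)$ and $T=(H-E)\mathbf{1}_I(H)$. Then $X-GXT$ has rank at most $2$, so $X-G^mXT^m$ has rank at most $2m$. Since $|G^mXT^m|\leq2^{-m}$, the singular values of $X$ of index $2m+1$ and $2m+2$ are at most $2^{-m}$. As $\nu_N(I)$ is the square of the Hilbert--Schmidt norm of $X$, it is at most $2\sum_{m\geq0}4^{-m}<3$.
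\end{proof}

We now discard the resonant energies by the Borel--Cantelli lemma, as Avila did for the almost Mathieu operator (\cite{Avi08}).

\begin{proof}[Proof of Theorem~\ref{thmA}]
Increasing $\tau$ slightly, we may assume $\tau>d$. We apply Theorem~\ref{thmC} with $\Lambda$ so large that $C\Lambda^{d-\tau}\leq1/2$. Note that $\gamma\leq1/2$, so $\Sigma\subseteq[-3,3]$.

Let $N=N_j$, and let $I\subseteq[-3,3]$ be a closed interval with no eigenvalue of $D_N$ in its interior. Cutting $I$ dyadically towards its two ends, we split it into $O(\log N)$ intervals of type $(a)$ and two intervals of length at most $N^{-3}/2$. By $(1)$, each of the last two either misses $\Sigma$ or is of type $(b)$. Thus $\nu_N(I)\lesssim\log N$, and Lemma~\ref{compare} together with $(1)$ gives
\[ \mu(I)=\mu(I\cap\Sigma)\lesssim C^j\,\frac{\log N_j}{N_j}\lesssim jC^j\Lambda^{-j\tau}\log\Lambda. \]
By $(2)$, the set $\mathcal{R}_j$ is covered by at most $c^{-1}j\Lambda^{jd}$ such intervals. Their union has measure $O(c^{-1}j^22^{-j}\log\Lambda)$, which is summable in $j$. So $\mu$-almost every energy lies in only finitely many $\mathcal{R}_j$, and by $(3)$ the measure $\mu$ is carried by the union of the closed sets
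\[ \mathcal{B}_m=\{E \;|\; |S_n(y)|\leq m \text{ for all } n\geq0,\ y\in\T^d\}, \quad m\geq1. \]
That $\mu$ is absolutely continuous on $\mathcal{B}_m$ is classical (\cite{GP87}), and also follows from the two lemmas. Let $I$ be an interval which meets $\mathcal{B}_m$, with $0<|I|\leq(4m)^{-1}$, and take $N=\lfloor(2m|I|)^{-1}\rfloor$. Then $I$ is of type $(b)$, so $(N-1)m^{-2}\mu(I\cap\mathcal{B}_m)\leq6$ and $\mu(I\cap\mathcal{B}_m)\leq36m^3|I|$. Hence $\mu$ and all the $\mu_n$ are absolutely continuous.
\end{proof}

\section{Proof of Theorem~\ref{thmC}}\label{s3}

Let $p$ be the least integer greater than $2\tau$. Throughout, $\Lambda$ is larger than a constant depending only on $d,\tau,l$, and implied constants do not depend on it. For $j\geq0$ we set
\begin{equation}\label{scales}
s_j=\Lambda^{-j}, \quad K_j=\Lambda^{j+1}, \quad h_j=\tfrac12\gamma(2K_j)^{-\tau}, \quad \delta_j=\Lambda^{-p}h_j, \quad \eta=\Lambda^{2\tau-p}.
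\end{equation}
Thus $\delta_{j+1}=\Lambda^{-\tau}\delta_j$, and $\eta$ is as small as we wish. We assume that
\begin{equation}\label{small}
\epsilon=|V|_{C^l}\leq\eta\delta_1^2,
\end{equation}
which is a condition of the form $\epsilon\leq c\gamma^2$.

We write $R_t$ for the rotation of angle $\pi t$, and
\[ (B\star A)(x)=B(x+\alpha)^{-1}A(x)B(x). \]
Our conjugacies $B$ are defined on $\R^d$ and are $\Z^d$-periodic up to sign, so $B\star A$ is periodic when $A$ is. We often use that $|B^{-1}|=|B|$ in $\mathrm{SL}(2,\C)$.

\subsection{Analytic smoothing}

Let $|f|_s$ be the supremum of $|f|$ on the strip $\max_i|\mathrm{Im}\,x_i|\leq s$, so that $|f|_0$ is the supremum on $\R^d$. Fix a real Schwartz function $\phi$ on $\R^d$ whose Fourier transform equals $1$ near the origin and is supported in $|\xi_1|+\cdots+|\xi_d|\leq1$. For a periodic function $f$,
\[ \Pi_Kf(x)=\int_{\R^d}f(x-y/K)\phi(y)\,dy \]
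is a trigonometric polynomial with frequencies $|k|\leq K$. Put $V_0=0$ and $V_j=\Pi_{\Lambda^j}V$ for $j\geq1$. The following estimates are standard (see~\cite{Zeh75}).

\begin{proposition}\label{smoothing}
For $j\geq0$ we have $|V-V_j|_0\lesssim\epsilon\Lambda^{-jl}$ and $|V_{j+1}-V_j|_{s_{j+1}}\lesssim\epsilon\Lambda^{-jl}$. If $f$ is periodic and analytic on the strip of width $s$, then
\[ |\Pi_Kf|_s\lesssim|f|_s, \qquad |f-\Pi_Kf|_{s/2}\lesssim(Ks)^{-p}|f|_s. \]
\end{proposition}

\begin{proof}
The function $\phi$ has integral one and its other moments vanish. Taylor's formula then gives the first estimate and, with Cauchy's inequalities, the last one. The third is immediate. The second follows from the first and Bernstein's inequality $|f|_s\leq e^{2\pi Ks}|f|_0$ for trigonometric polynomials with frequencies $|k|\leq K$.
\end{proof}

\subsection{Analytic KAM step}

We need to solve the linearized equation with the loss of exactly one small divisor. Optimal estimates of this kind go back to R\"ussmann (\cite{Rus75}); the version below is a form of Bohr's inequality.

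\begin{lemma}\label{cohom}
Let $t\in\R$, $0<h\leq1/2$, and let $g$ be a trigonometric polynomial whose frequencies $k$ all satisfy $\|k\cdot\alpha-t\|\geq h$. The trigonometric polynomial $y$ with the same frequencies which solves $e^{-2\pi it}y(x+\alpha)-y(x)=g(x)$ satisfies $|y|_s\lesssim h^{-1}|g|_s$ for all $s\geq0$.
\end{lemma}

\begin{proof}
Multiply $(e^{2\pi i\theta}-1)^{-1}$ by a cut-off which vanishes for $\|\theta\|\leq h/2$ and equals $1$ for $\|\theta\|\geq h$. This gives a smooth function $\psi$ on $\T$ with $|\psi|_{L^2}\lesssim h^{-1/2}$ and $|\psi'|_{L^2}\lesssim h^{-3/2}$. The Cauchy--Schwarz inequality, applied separately to $|n|\leq1/h$ and $|n|>1/h$, yields $\sum_n|\hat\psi(n)|\lesssim h^{-1}$. Comparing Fourier coefficients, we see that $y(x)=\sum_n\hat\psi(n)e^{-2\pi int}g(x+n\alpha)$.
\end{proof}

We say that $t\in\R$ is \emph{resonant at step $j$} if $\|t-k\cdot\alpha\|<h_j$ for some $|k|\leq K_j$, possibly $k=0$. By~\eqref{dioph} and~\eqref{scales}, this $k$ is unique. If $t$ is not resonant we put $k=0$.

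\begin{proposition}\label{step}
Let $t\in\R$, let $k$ be as above, and let $F:\T^d\to\mathrm{sl}(2,\R)$ be analytic with $\varepsilon=|F|_{s_j}\leq\delta_j$. There are analytic maps $Y,F^+:\T^d\to\mathrm{sl}(2,\R)$ and a constant $Z\in\mathrm{sl}(2,\R)$ such that $\Phi(x)=e^{Y(x)}R_{k\cdot x}$ satisfies
\[ \Phi\star(R_te^F)=R_{t-k\cdot\alpha}\,e^Ze^{F^+}, \]
with
\[ |Y|_{s_j}\lesssim\varepsilon/h_j\leq\Lambda^{-p}, \quad |\Phi|_{s_{j+1}}\lesssim1, \quad |Z|\lesssim\varepsilon, \quad |F^+|_{s_{j+1}}\lesssim\Lambda^{-p}\varepsilon. \]
If $t$ is not resonant, then $e^Z$ is a rotation.
\end{proposition}

\begin{proof}
We use a unitary basis of $\C^2$ in which $R_t=\mathrm{diag}(e^{i\pi t},e^{-i\pi t})$ and, for real $x$,
\[ G=\Pi_{K_j}F=\begin{pmatrix}ia&b\\ \bar b&-ia\end{pmatrix} \]
with $a$ real. Let $Z$ be the matrix of the same form in which $a$ is replaced by its average, and $b$ by its Fourier coefficient $\hat b(k)$ if $t$ is resonant and by $0$ otherwise. Each non-zero entry of $G_0=R_{k\cdot x}ZR_{-k\cdot x}$ is a single Fourier mode of the corresponding entry of $G$. Hence $|Z|\lesssim\varepsilon$, and $U=G-G_0$ satisfies $|U|_{s_j}\lesssim\varepsilon$. We solve
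\[ R_{-t}Y(x+\alpha)R_t-Y(x)=U(x) \]
entry by entry, using Lemma~\ref{cohom} with $h=h_j$ and with $0$, $t$ or $-t$ as parameter. The solution has the same symmetries as $U$, and $|Y|_{s_j}\lesssim\varepsilon/h_j$.

The map $(Y,U,F)\mapsto e^{-Y-U}e^Fe^Y$ is analytic and equals $\Id$ when $U=F=0$. For bounded arguments it therefore equals
\[ \Id+F-U+O\big((|Y|+|U|+|F|)(|U|+|F|)\big). \]
Since $K_js_j=\Lambda$, Proposition~\ref{smoothing} gives $|F-G|_{s_{j+1}}\lesssim\Lambda^{-p}\varepsilon$. So on the strip of width $s_{j+1}$,
\[ e^Y\star(R_te^F)=R_te^{-Y-U}e^Fe^Y=R_t\big(\Id+G_0+O(\Lambda^{-p}\varepsilon)\big). \]
On this strip $|R_{k\cdot x}|\leq e^{\pi}$, because $K_js_{j+1}=1$. Conjugating by $R_{k\cdot x}$ we obtain $R_{t-k\cdot\alpha}(\Id+Z+O(\Lambda^{-p}\varepsilon))$, which has the stated form.
\end{proof}

After a resonant step, the constant part may be too far from the rotations for the next step to apply. We correct this by a diagonal conjugacy, a usual device near parabolic matrices (see~\cite{AJ10},~\cite{CCYZ19}). We take the smallest one that works, and this yields the lower bound~\eqref{seen}. The distance from $M\in\mathrm{SL}(2,\R)$ to the rotations is measured by $\Delta(M)=|M|-|M|^{-1}$. Note that $\Delta(M)^2+2$ is the sum of the squares of the entries of $M$.

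\begin{proposition}\label{rescale}
Let $M\in\mathrm{SL}(2,\R)$ and $0<\delta\leq1$. There is $P\in\mathrm{SL}(2,\R)$, equal to $\Id$ if $\Delta(M)\leq\delta$, such that $|P|^2\leq\max\{1,2\Delta(M)/\delta\}$ and $\tilde M=P^{-1}MP$ satisfies one of the following:

\noindent
$(i)$ $\Delta(\tilde M)\leq\delta$, and there is an integer $0\leq n\leq1/\delta$ such that
\begin{equation}\label{seen}
|P|\,|v|\lesssim|Pv|+|P\tilde M^nv|, \quad v\in\R^2;
\end{equation}

\noindent
$(ii)$ $\tilde M$ is symmetric and $\Delta(\tilde M)>\delta$.
\end{proposition}

\begin{proof}
If $\Delta(M)\leq\delta$, take $P=\Id$ and $n=0$. Otherwise, after conjugating by a rotation, we may assume that
\[ M=\begin{pmatrix}m&a\\b&m\end{pmatrix}, \quad m^2-ab=1, \quad |a|\geq|b|, \quad \Delta(M)=|a+b|>\delta. \]
Let $P=\mathrm{diag}(r^{1/2},r^{-1/2})$ with $1\leq r\leq r_*=|a/b|^{1/2}\in[1,+\infty]$. The off-diagonal entries of $\tilde M$ are $\tilde a=a/r$ and $\tilde b=br$, with $|\tilde a|\geq|\tilde b|$ and $\Delta(\tilde M)=|\tilde a+\tilde b|$. We choose $r$ with $\Delta(\tilde M)=\delta$ if this is possible, and $r=r_*$ if not.

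If $ab\leq0$, then $\Delta(\tilde M)=|a|/r-|b|r\leq\Delta(M)/r$, and $\Delta(\tilde M)$ tends to $0$ as $r\to r_*$. So the first choice is possible and $r\leq\Delta(M)/\delta$. If $ab>0$, the second choice gives $(ii)$. In every case $|\tilde a|\geq\delta/2$, which for $ab>0$ gives $r\leq2|a|/\delta\leq2\Delta(M)/\delta$.

It remains to prove~\eqref{seen} when $\Delta(\tilde M)=\delta$. For $1\leq n\leq1/\delta$ we have $|\tilde M^n|\leq(1+\delta)^n\leq3$. The upper right entry of $\tilde M^n$ is $U_{n-1}(m)\tilde a$, where $U_{n-1}$ is the Chebyshev polynomial of the second kind. If $|m|\geq1$, take $n=\lfloor1/\delta\rfloor$; then $|U_{n-1}(m)|\geq n$. If $|m|=\cos\theta$ with $0<\theta\leq\pi/2$, take $n=\lfloor\min\{1/\delta,\pi/(2\theta)\}\rfloor$; then
\[ |U_{n-1}(m)|=\frac{\sin n\theta}{\sin\theta}\geq\frac{2n}{\pi}, \qquad |\tilde a|\geq|ab|^{1/2}=\sin\theta\geq\frac{2\theta}{\pi}. \]
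In both cases $n|\tilde a|\geq1/4$, so the upper right entry has modulus at least $1/(2\pi)$. Consequently $|v|\lesssim|y|+|y'|$, where $y$ and $y'$ are the first coordinates of $v$ and $\tilde M^nv$. Since $|Pv|\geq|P||y|$ and $|P\tilde M^nv|\geq|P||y'|$, we get~\eqref{seen}.
\end{proof}

\subsection{Iteration and convergence}

Let $S^j$ be the matrix $S$ with $V$ replaced by $V_j$. We use the following part of Johnson's theorem (\cite{Joh86}, see also~\cite{Dam17}): if $|S_n(x)|\geq b\rho^n$ for some $b>0$, $\rho>1$ and all $x\in\T^d$, $n\geq0$, then $E\notin\Sigma$.

\begin{proposition}\label{iterative}
Let $E\in\Sigma$. There are conjugacies
\[ B_0=\Id, \quad B_{j+1}=B_j\Phi_jP_j, \quad \Phi_j=e^{Y_j}R_{k_j\cdot x}, \quad P_j\in\mathrm{SL}(2,\R), \]
with $Y_0=0$ and $k_0=0$, such that the following holds for $j\geq1$, with a constant $C_0\lesssim1$.

\noindent
$(a)$ $B_j\star S^j=R_{t_j}e^{F_j}$ with $a_j=|F_j|_{s_j}/\delta_j\leq1$, and $\Phi_j$ is given by Proposition~\ref{step} applied to $t_j$ and $F_j$.

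\noindent
$(b)$ With $w_j=|P_0|\cdots|P_{j-1}|$, we have $|B_j|_{s_j}\leq C_0^jw_j$ and $w_j^2\leq C_0^j/\delta_j$.

\noindent
$(c)$ On $\R^d$ we have
\[ B_j\star S=M_j(\Id+O(\eta\delta_j))=R_{t_j}(\Id+O(\delta_j)), \]
where $M_j$ is constant. Moreover, alternative $(i)$ of Proposition~\ref{rescale} holds with $P=P_{j-1}$, $\tilde M=M_j$, $\delta=\delta_j$ and an integer $n=n_j$.

\noindent
$(d)$ If $t_j$ is not resonant at step $j$, then $B_{j+1}=B_je^{Y_j}$ and $a_{j+1}\lesssim\eta(a_j+2^{-j})$.
\end{proposition}

\begin{proof}
Suppose that $B_j$ and $\Phi_j$ have been constructed for some $j\geq0$. Then
\[ (B_j\Phi_j)\star S^j=Me^{F^+} \]
with $M$ constant. For $j=0$ we have $M=S^0$, $\Delta(M)=|E|\leq3$ and $F^+=0$, and we set $a_0=0$. For $j\geq1$, Proposition~\ref{step} gives $\Delta(M)\lesssim\delta_j$ and $|F^+|_{s_{j+1}}\lesssim\Lambda^{-p}a_j\delta_j$.

We apply Proposition~\ref{rescale} to $M$ with $\delta=\delta_{j+1}$, and set $P_j=P$ and $M_{j+1}=\tilde M$. Then $|P_0|^2\leq6/\delta_1$, and $|P_j|^2\lesssim\Lambda^\tau$ for $j\geq1$. Since $|\Phi_j|_{s_{j+1}}\lesssim1$, property $(b)$ holds at rank $j+1$ if $C_0$ is large enough.

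Let $J=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Then $S=S^j(\Id+(V-V_j)J)$, and so
\[ B_{j+1}\star S=M_{j+1}\exp(P_j^{-1}F^+P_j)\big(\Id+(V-V_j)B_{j+1}^{-1}JB_{j+1}\big). \]
The same identity holds with $S^{j+1}$ and $V_{j+1}$ in place of $S$ and $V$. We have
\[ |P_j^{-1}F^+P_j|_{s_{j+1}}\lesssim\Lambda^{\tau-p}a_j\delta_j=\eta a_j\delta_{j+1}. \]
By $(b)$ and~\eqref{small}, we also have
\[ \epsilon\Lambda^{-jl}|B_{j+1}|_{s_{j+1}}^2\leq\eta\,C_0^{3j+3}\Lambda^{-j(l-2\tau)}\delta_{j+1}\lesssim\eta2^{-j}\delta_{j+1}. \]
This is the only place where $l>2\tau$ is used. By Proposition~\ref{smoothing}, both $B_{j+1}\star S$ on $\R^d$ and $B_{j+1}\star S^{j+1}$ on the strip of width $s_{j+1}$ are of the form
\begin{equation}\label{form}
M_{j+1}\big(\Id+O(\eta(a_j+2^{-j})\delta_{j+1})\big).
\end{equation}

Let us exclude alternative $(ii)$. In that case, with $\delta=\delta_{j+1}$, there are orthonormal coordinates in which $M_{j+1}=\pm\mathrm{diag}(\rho,\rho^{-1})$ with $\rho^2>1+\delta$. The form $Q(v)=v_1^2-v_2^2$ then satisfies $Q(M_{j+1}v)\geq Q(v)+\delta|v|^2/2$. As $\eta$ is small, \eqref{form} shows that $A=B_{j+1}\star S$ satisfies
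\[ Q(A(x)v)\geq Q(v)+\delta|v|^2/4\geq(1+\delta/4)Q(v). \]
So the iterates of $A$ grow exponentially, uniformly in $x$. Since $B_{j+1}$ is bounded, so do the $S_n(x)$, which contradicts $E\in\Sigma$.

Hence $(i)$ holds, and the polar decomposition gives $M_{j+1}=R_{t_{j+1}}e^X$ with $|X|\leq\delta_{j+1}/2$. Together with~\eqref{form}, this proves $(c)$ at rank $j+1$. It also gives $B_{j+1}\star S^{j+1}=R_{t_{j+1}}e^{F_{j+1}}$ with
\[ |F_{j+1}|_{s_{j+1}}\leq|X|+O(\eta(a_j+2^{-j})\delta_{j+1})\leq\delta_{j+1}, \]
which is $(a)$. Finally, if $j\geq1$ and $t_j$ is not resonant, then $k_j=0$ and $M$ is a rotation. So $P_j=\Id$ and $X=0$, and $(d)$ follows.
\end{proof}

On $\R^d$, the hyperbolic distance between the graphs $\Gamma_j=B_j\cdot i$ and $\Gamma_{j+1}$ is $2\log|P_j|+O(\Lambda^{-p})$, however large $k_j$ is. Thus $w_j$ records the total displacement of the graph. We will show that solutions actually reach the size $w_j$, so that this large factor cancels in the lower bound of $(1)$.

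\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $N_j=\lfloor3/\delta_j\rfloor+1\geq\Lambda^{j\tau}$. For each $E\in\Sigma$ we fix a construction as in Proposition~\ref{iterative}, and we let $\mathcal{R}_j$ be the set of $E$ for which $t_j$ is resonant at step $j$. By $(c)$, the iterates
\[ A^j_n(x)=B_j(x+n\alpha)^{-1}S_n(x)B_j(x) \]
of $B_j\star S$ satisfy, for real $x$,
\begin{equation}\label{iterates}
|A^j_n(x)|\lesssim1, \quad |A^j_n(x)-M_j^n|\lesssim\eta, \quad 0\leq n\leq N_j.
\end{equation}

\emph{Proof of $(1)$.} By~\eqref{iterates} and $(b)$ we have $|S_n(x)|\lesssim C_0^{3j}N_j$ for $n\leq N_j$. For large $\Lambda$ this gives the upper bound.

For the lower bound, define sets of integers by $\mathcal{I}_0=\{0\}$ and $\mathcal{I}_{j+1}=\mathcal{I}_j\cup(n_{j+1}+\mathcal{I}_j)$. The set $\mathcal{I}_j$ has at most $2^j$ elements and lies in $[0,2/\delta_j]$. We claim that, for some $C_1\lesssim1$,
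\begin{equation}\label{claim}
\max_{n\in\mathcal{I}_j}|S_n(x)B_j(x)v|\geq C_1^{-j}w_j|v|, \quad x\in\R^d,\ v\in\R^2.
\end{equation}
This is clear for $j=0$, with $w_0=1$. Assume it for $j$. For real $x$, the matrix $\Phi_j(x)$ is close to a rotation, so $|\Phi_j(x)^{-1}|\leq2$ and
\[ \max_{n\in\mathcal{I}_j}|S_n(x)B_{j+1}(x)v|\geq\tfrac12C_1^{-j}w_j|P_jv|. \]
Put $m=n_{j+1}$. The same inequality, at the point $x+m\alpha$ and for the vector $A^{j+1}_m(x)v$, reads
\[ \max_{n\in m+\mathcal{I}_j}|S_n(x)B_{j+1}(x)v|\geq\tfrac12C_1^{-j}w_j|P_jA_m^{j+1}(x)v|. \]
By~\eqref{seen} and~\eqref{iterates},
\[ |P_j||v|\lesssim|P_jv|+|P_jA_m^{j+1}(x)v|+\eta|P_j||v|, \]
and the last term can be absorbed on the left. This proves~\eqref{claim} for $j+1$ if $C_1$ is large enough.

Now let $m$ be any integer with $1\leq m\leq1/\delta_j$. Then $S_m(x)v=B_j(x+m\alpha)v'$ with $v'=A^j_m(x)B_j(x)^{-1}v$, and $|v|\lesssim C_0^jw_j|v'|$ by $(b)$ and~\eqref{iterates}. Applying~\eqref{claim} to $x+m\alpha$ and $v'$, we get
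\[ |v|\lesssim(C_0C_1)^j\max_{n\in\mathcal{I}_j}|S_{m+n}(x)v|. \]
We square this and sum over $m$. Each index $m+n$ lies between $1$ and $N_j-1$ and occurs at most $2^j$ times. This gives the lower bound in $(1)$, with $C\lesssim1$.

\emph{Proof of $(2)$.} We parametrize lines in $\R^2$ by their angle $\pi y$, $y\in\R/\Z$, and lift the action of matrices to $y\in\R$. The matrix $S(x)$ is $R_{1/2}$ followed by an upper triangular shear. Let $f_x$ be the translation by $1/2$ followed by the lift of the shear which fixes the integers, and put $y_n=f_{x+(n-1)\alpha}\circ\cdots\circ f_x(0)$. The integer part of $y_n$ increases by one at each sign change of the solution with $u_{-1}=0$ and $u_0=1$. So Sturm's oscillation theorem gives $\zeta_N(x,E)=y_N+O(1)$.

The factor $R_{k_i\cdot x}$ of $B_j(x)$ lifts to the translation by $k_i\cdot x$. Each of the other $2j$ factors has a lift, continuous in $x$, which moves points by $O(1)$. Hence $B_j(x)$ has a lift $b_x$, continuous in $x\in\R^d$, with
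\[ b_x(y)=y+k'\cdot x+O(j), \quad k'=k_0+\cdots+k_{j-1}. \]
By $(c)$ and continuity, there is an integer $m$, independent of $x$ and $y$, such that
\[ b_{x+\alpha}^{-1}\circ f_x\circ b_x(y)=y+t_j+m+O(\delta_j). \]
Composing $N=N_j$ of these maps, we find
\[ \zeta_N(x,E)=N(t_j+m+k'\cdot\alpha)+O(j). \]
If $E\in\mathcal{R}_j$, then $N\|t_j-k_j\cdot\alpha\|\leq Nh_j\lesssim\Lambda^p$. So $\zeta_N(x,E)$ is within $O(j+\Lambda^p)$ of the set $N(k\cdot\alpha+\Z)$, where $k=k'+k_j$ satisfies $|k|\leq2K_j$. As $\zeta_N(x,E)$ is an integer between $0$ and $N$, it takes $O((j+\Lambda^p)K_j^d)$ values on $\mathcal{R}_j$. This is $(2)$, after decreasing $c$.

\emph{Proof of $(3)$.} If $t_j$ is non-resonant for all large $j$, then $(d)$ shows that $\sum a_j<\infty$. For large $j$ we have $B_{j+1}=B_je^{Y_j}$ with $|Y_j|_0\lesssim a_j$, so $B_j$ converges uniformly on $\R^d$ to a bounded map $B$. By $(c)$, the values of $B\star S$ are rotations. Hence $|S_n(x)|\leq|B|_0^2$ for all $n$ and $x$.
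\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{s4}

Trapping at the edge of the spectrum is known for strongly coupled quasi-periodic operators on the real line (\cite{FSW90}). Here we produce it with slowly varying modes. To avoid a multiscale analysis, we put independent random parameters in the potential and use a Wegner estimate (\cite{Weg81}), an idea which we take from Chulaevsky (\cite{Chu12}).

We use the following classical facts (see~\cite{Dam17}). The normalized eigenvalue counting measures of $D_N(x)$ converge to a continuous probability measure $\mathcal{N}$, the density of states. The Thouless formula $L(z)=\int\log|z-E|\,d\mathcal{N}(E)$ holds for all $z\in\C$. If $\mathrm{Im}\,z>0$, the equation $H_xu=zu$ has a nowhere vanishing solution which is square summable at $+\infty$, unique up to a factor, and $L(z)=-\int\log|u_0/u_{-1}|\,dx$. Finally, if $L>0$ on an open interval, then $H_x$ has no absolutely continuous spectrum there. This is the Ishii--Pastur theorem for almost every $x$, and it holds for every $x$ by~\cite{LS99}.

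We write $E_+=\max\Sigma$, let $q$ be the least integer greater than $l+d$, and set
\[ \kappa=\frac{1}{8q+4}, \qquad \mathcal{H}=\sup_I\frac{\mathcal{N}(I)}{|I|^\kappa}, \]
the supremum being over all intervals. In this section, implied constants depend only on $d$, $l$ and the coupling $\lambda\neq0$. In particular they do not depend on $\alpha$.

\subsection{Regularity of the density of states}

Let $g'_k,g''_k$ be independent standard Gaussian variables, and
\[ W_0(x)=\sum_{k\in\Z^d}(1+|k|)^{-q}\big(g'_k\cos(2\pi k\cdot x)+g''_k\sin(2\pi k\cdot x)\big). \]
Since $q>l+d$, the series converges almost surely in $C^l$, and $\E|W_0|_{C^l}<\infty$.

\begin{proposition}\label{holder}
For every continuous function $U$ and every $\lambda\neq0$, the potential $U+\lambda W_0$ satisfies $\E\,\mathcal{H}\lesssim1$.
\end{proposition}

\begin{proof}
Let $E_1(x)\leq\cdots\leq E_n(x)$ be the eigenvalues of $D_n(x)$, and let $\mathcal{N}_n$ be their normalized counting measure, averaged over $x$. Cutting a long box into boxes of length $n$ is a perturbation of rank at most two per box. Hence $\mathcal{N}(I)\leq\mathcal{N}_n(I)+O(1/n)$ for every interval $I$.

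Call a pair $(x,x')$ separated if the sets $\{x+m\alpha\}_{0\leq m<n}$ and $\{x'+m\alpha\}_{0\leq m<n}$ are at distance at least $n^{-2}$ in $\T^d$. The other pairs form a set of measure $O(1/n)$. For a separated pair, mollifying an indicator function gives a smooth function $f$, equal to $1$ on the first set and to $0$ on the second, with $|f|_{C^q}\lesssim n^{2q}$. We write
\[ f(y)=\sum_k(1+|k|)^{-q}\big(b'_k\cos(2\pi k\cdot y)+b''_k\sin(2\pi k\cdot y)\big), \quad b'_k-ib''_k=(1+|k|)^q\hat f(k). \]
By Parseval's identity, the $\ell^2$ norm $\beta$ of these coefficients is $O(n^{2q})$. The variable $\xi=\beta^{-1}\sum(b'_kg'_k+b''_kg''_k)$ is standard Gaussian. It is uncorrelated with $W_0-\xi f/\beta$, and thus independent of it.

Conditionally on $W_0-\xi f/\beta$, each $E_a(x)$ is a constant plus $\lambda\xi/\beta$, while each $E_{a'}(x')$ is constant. With $r_n=n^{-2q-1}$, the probability that $|E_a(x)-E_{a'}(x')|\leq r_n$ is therefore $O(\beta r_n)=O(1/n)$. Averaging over $a,a',x,x'$, we obtain
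\[ \E\sup_{|I|=r_n}\mathcal{N}_n(I)^2\leq\E\,(\mathcal{N}_n\otimes\mathcal{N}_n)\{|E-E'|\leq r_n\}\lesssim1/n. \]
So $\E\sup_{|I|=r_n}\mathcal{N}(I)\lesssim n^{-1/2}=n^{-1/4}r_n^\kappa$. The result follows by summing over the powers of two $n$.
\end{proof}

\subsection{Barriers at the edge of the spectrum}

The next statement is deterministic.

\begin{proposition}\label{barrier}
Let $V$ be a continuous potential with $\mathcal{H}<\infty$. Then $L$ is continuous on $\R$. Suppose moreover that, for some $0<a\leq1$ and some integer $T\geq1$, the inequality $D_{2T+1}(x)\leq E_+-a^2$ holds on a set of phases of measure at least $1/2$. Then
\begin{equation}\label{lower}
(T+1)L(E_+)\geq aT/4-\log(4a^{-2}T^{1/\kappa})-O(\mathcal{H}).
\end{equation}
\end{proposition}

\begin{proof}
For $E\in\R$ and $y>0$, the Thouless formula gives
\begin{equation}\label{thouless}
0\leq L(E+iy)-L(E)=\frac12\int\log\Big(1+\frac{y^2}{(E-E')^2}\Big)d\mathcal{N}(E')\lesssim\mathcal{H}y^\kappa.
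\end{equation}
In particular $L$ is a uniform limit of continuous functions on $\R$.

Take $z=E_++iy$ with $y=T^{-1/\kappa}$, and let $u$ be the solution which is square summable at $+\infty$, normalized by $u_{-1}=1$. Then $(u_n)_{n\geq0}=(z-H_x^+)^{-1}e_0$, where $H_x^+$ is the restriction of $H_x$ to $n\geq0$. Hence $|u_n|\leq1/y$ for all $n\geq0$ and all $x$.

When $D=D_{2T+1}(x)\leq E_+-a^2$, we improve this by the argument of Combes and Thomas (\cite{CT73}). If we conjugate $z-D$ by the diagonal matrix $e^{\pm an/2}$, the real part of the result is at least $a^2-2(\cosh(a/2)-1)\geq a^2/2$. So the $(m,n)$ entry of $(z-D)^{-1}$ has modulus at most $2a^{-2}e^{-a|m-n|/2}$. On the box we have $(z-D)u=u_{-1}e_0+u_{2T+1}e_{2T}$, and therefore
\[ |u_T|\leq4a^{-2}y^{-1}e^{-aT/2}. \]
It follows that
\[ (T+1)L(z)=-\int\log|u_T|\,dx\geq aT/4-\log(4a^{-2}y^{-1}), \]
and we conclude with~\eqref{thouless}.
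\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By~\eqref{approx}, there are $k_j\in\Z^d$, $j\geq1$, with $|k_j|\geq j+2$ and $|k_j|^{l/2}\|k_j\cdot\alpha\|\log|k_j|\leq j^{-4}$. Put
\[ a_j=j^{-2}|k_j|^{-l/2}, \qquad T_j=\lceil j^3|k_j|^{l/2}\log|k_j|\rceil, \]
so that
\begin{equation}\label{choice}
T_j\|k_j\cdot\alpha\|\leq2/j, \quad a_jT_j\geq j\log|k_j|, \quad \log(4a_j^{-2}T_j^{1/\kappa})\lesssim\log|k_j|.
\end{equation}
Let $g_j$ be further independent standard Gaussian variables, and
\[ W(x)=W_0(x)+\sum_{j\geq1}g_j\,j^2a_j^2\cos(2\pi k_j\cdot x). \]
Since $j^2a_j^2=j^{-2}|k_j|^{-l}$, we have $W\in C^l$ almost surely. Fix a continuous function $U$ and $\lambda\neq0$. We claim that, almost surely, the potential $U+\lambda W$ satisfies
\begin{equation}\label{goal}
\mathcal{H}<\infty \quad\text{and}\quad L(E_+)>0.
\end{equation}
The first property follows from Proposition~\ref{holder}, by conditioning on the $g_j$.

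For the second, let $\mathcal{E}_j(x)\leq E_+$ be the largest eigenvalue of $D_{2T_j+1}(x)$, and let $X_j$ be the set of $x$ with $\mathcal{E}_j(x)>E_+-a_j^2$. By~\eqref{choice}, the function $\cos(2\pi k_j\cdot(x+n\alpha))$ varies by $O(1/j)$ for $0\leq n\leq2T_j$. So adding $t$ to $g_j$ changes $\mathcal{E}_j(x)-\mathcal{E}_j(x')$ by
\[ \lambda t\,j^2a_j^2\big(\cos(2\pi k_j\cdot x)-\cos(2\pi k_j\cdot x')+O(1/j)\big). \]
Suppose that the two cosines differ by at least $j^{-1/2}$, and that $j$ is large. With the other variables fixed, the values of $g_j$ for which $|\mathcal{E}_j(x)-\mathcal{E}_j(x')|<a_j^2$ then lie in an interval of length $O(j^{-3/2})$. So the probability that $x$ and $x'$ both belong to $X_j$ is $O(j^{-3/2})$. The measure of the remaining pairs $(x,x')$ tends to zero, because $k_j\cdot x$ is uniformly distributed in $\T$. Hence $\E\,\Leb(X_j)^2\to0$.

By Fatou's lemma, almost surely $\Leb(X_j)\leq1/2$ for infinitely many $j$. For these $j$, Proposition~\ref{barrier} and~\eqref{choice} give
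\[ (T_j+1)L(E_+)\geq(j/4-O(1))\log|k_j|-O(\mathcal{H}), \]
which is positive for large $j$. This proves~\eqref{goal}.

Now let $U\in C^l$ and $\sigma>0$, and put $V=U+\sigma W$. For each $\lambda\neq0$, the potential $\lambda V$ satisfies~\eqref{goal} almost surely. This is a Borel condition on the potential, since $E_+$ is continuous while $\mathcal{H}$ and $L$ are semi-continuous. By Fubini's theorem, almost surely it holds for almost every $\lambda$. As $U$ and $\sigma$ are arbitrary, the functions $V$ with this property are dense in $C^l$.

When~\eqref{goal} holds, $L$ is continuous, hence positive on an open interval containing $E_+$. For every $x$, this interval meets the spectrum of $H_x$ and carries no absolutely continuous spectrum. So it carries singular spectrum.
\end{proof}

\begin{remark}\label{uniform}
The same two propositions show that the smallness condition in Theorem~\ref{thmA} must depend on the frequency, however large $l$ is. Let $0<\sigma\leq1$, and choose $\lambda>0$ with $\E|\lambda W_0|_{C^l}\leq\sigma/24$. By Proposition~\ref{holder} and Markov's inequality, for every $\alpha$ there is a realization of $V=\sigma\cos(2\pi x_1)+\lambda W_0$ with $|\lambda W_0|_{C^l}\leq\sigma/8$ and with $\mathcal{H}$ bounded independently of $\alpha$. Take $a^2=\sigma/4$, and fix $T$, independent of $\alpha$, for which the right-hand side of~\eqref{lower} is positive. If $\|\alpha_1\|$ is small enough, then $E_+\geq2+\sigma/2$, as one sees from a long box at $x=0$, while $D_{2T+1}(x)\leq2+\sigma/4$ whenever $\cos(2\pi x_1)\leq0$. Thus for all such $\alpha$, including Diophantine ones, there is a potential of $C^l$ norm at most a constant times $\sigma$ with singular spectrum.
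\end{remark}

\end{document}
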